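# Almost all eigenfunctions of a planar domain have many nodal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded Lipschitz domain in the plane, with Dirichlet or Neumann conditions, and for every orthonormal eigenbasis, the $k$-th eigenfunction has at least $k^{1/4-o(1)}$ nodal domains for a density-one set of $k$. The same bound holds for a positive proportion of $k$ on every compact surface with smooth nonempty boundary, except possibly the round hemisphere. In particular, the nodal count is unbounded on all these domains and surfaces, which answers a question of T. Hoffmann-Ostenhof for them. No ergodicity, symmetry or arithmetic structure is assumed. We also prove the conjecture of Helffer and Persson Sundqvist on the Neumann square, with the sharp exponent.

## 1. Introduction

Let $(u_k)_{k\ge1}$ be a real orthonormal basis of Laplace eigenfunctions on a planar domain or compact surface, ordered by their eigenvalues $\lambda_k$. In all cases below, $\lambda_k\asymp k$ for $k\ge2$. Write $\nu(u)$ for the number of nodal domains of $u$.

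Courant proved that $\nu(u_k)\le k$. No growing lower bound holds for all $k$: Stern found Dirichlet eigenfunctions of the square with arbitrarily large eigenvalue and two nodal domains (see [BH]). Hoffmann-Ostenhof [HO] asked whether there is always *some* sequence of eigenfunctions along which $\nu\to\infty$; see also [JZ2].

### Previous results

Apart from explicit examples and random eigenfunctions, the best results known to us require ergodicity or arithmetic.

* Jung and Zelditch proved that $\nu\to\infty$ along a density-one subsequence in two settings: for even or odd eigenfunctions on negatively curved surfaces with a reflection [JZ1], and on nonpositively curved surfaces with concave boundary [JZ2]. Hezari [He] extended this to all piecewise smooth ergodic billiards. See also Jang and Jung [JJ]. These results give no rate.
* In the setting of [JZ1], Zelditch [Ze] obtained the rate $(\log\lambda)^{K}$ for every $K<1/6$.
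* Power lower bounds, some of them conditional, are known for Hecke–Maass forms. They are due to Ghosh, Reznikov and Sarnak [GRS], Jung [Ju] and Zenz [Zen].
* Helffer and Persson Sundqvist [HPS, §10] conjectured that $\nu\to\infty$ along *every* sequence of Neumann eigenfunctions of the square with $\lambda\to\infty$. They proved it for combinations of $\cos px\cos qy$ and $\cos qx\cos py$.

### New results

**Theorem A.** *Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain, with Dirichlet or Neumann conditions. There is $C=C(\Omega)$ such that, for every real orthonormal eigenbasis and all $n\ge1$, $N\ge2$,*

$$\#\{k\le N:\ \nu(u_k)\le n\}\le C\,n\,N^{3/4}\log^2N. \tag{1}$$

*Consequently, for any positive sequence $\omega_k\to\infty$, the inequality*

$$\nu(u_k)\ge \frac{k^{1/4}}{\omega_k\log^2k} \tag{2}$$

*holds for a density-one set of $k$.*

*In the Dirichlet case it suffices that $\Omega$ be bounded and finitely connected, and that for some $a\in(\frac12,1]$,*

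$$|\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<r\}|=O(r^a). \tag{3}$$

*The exponents $\frac34$ in (1) and $\frac14$ in (2) then become $\frac54-\frac a2$ and $\frac a2-\frac14$.*

Lipschitz domains satisfy (3) with $a=1$. The last part also covers fractal domains such as the Koch snowflake.

Next let $M$ be a compact connected smooth Riemannian surface with smooth nonempty boundary. A *chord* is a geodesic segment in $M$ that meets $\partial M$ exactly at its two ends. Call it *regular* if it is transversal to $\partial M$ at both ends and the ends are not conjugate along it. The unit vectors over the interior $M^\circ$ that are tangent to regular chords form an open set $\mathcal R$. Let $\rho(M)\in[0,1]$ be its normalized Liouville measure.

**Theorem B.** *For Dirichlet or Neumann conditions on $M$ and every real orthonormal eigenbasis, (2) holds on a set of $k$ of lower density at least $\rho(M)$. Moreover, $\rho(M)>0$ unless $M$ is a round hemisphere.*

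On the hemisphere $\{z\ge0\}$, the Neumann eigenfunction $\operatorname{Re}(x+iy)^m$ and the Dirichlet eigenfunction $z\operatorname{Re}(x+iy)^m$ have $2m$ nodal domains. So the following statement has no exception.

**Corollary.** *Every compact surface with smooth nonempty boundary has sequences of Dirichlet and of Neumann eigenfunctions with $\lambda\to\infty$ and $\nu\ge\lambda^{1/4-o(1)}$.*

If the curvature is nonpositive and almost every geodesic reaches the boundary, then $\rho(M)=1$. This covers the surfaces of [JZ2]. It also covers the even and odd eigenfunctions of a closed negatively curved surface with a reflection whose fixed set separates. There the bound $(\log\lambda)^{1/6-\varepsilon}$ of [Ze] improves to $\lambda^{1/4-\varepsilon}$.

**Theorem C.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that every real Neumann eigenfunction $u$ of $(0,\pi)^2$, with eigenvalue $\lambda$, satisfies $\nu(u)\ge c_\varepsilon\lambda^{1/2-\varepsilon}$.*

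This proves the conjecture of [HPS] stated above. The exponent $\frac12$ is sharp, because $\cos nx$ has $n+1$ nodal domains. We do not claim that the exponent $\frac14$ in (2) is sharp, and we prove nothing for closed surfaces without a reflection.

### Method

As in [GRS, JZ1, JZ2], we count sign changes of the boundary data $f_k$ by comparing $\int|f_k|$ with the periods $\int_If_k$ over arcs. Those papers use $L^2$ lower bounds on prescribed arcs, and this is where ergodicity or arithmetic enters. We replace that input by two ingredients.

First, a Rademacher–Menshov argument controls the periods over all arcs at once. The arcs may then depend on $k$, and only a global lower bound for $\|f_k\|_{L^1}$ is needed.

Second, waves disperse as they cross the domain. With the Neumann normalization, this forces $\|f_k\|_{L^1}\gtrsim k^{-1/8}$, whereas typical periods are $O(k^{-1/4})$.

Constants $c,C>0$ may depend on the domain or surface.

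## 2. Sign changes and nodal domains

Let $\Gamma$ be the boundary of a compact connected surface. Cut its components open and identify $\Gamma$ with an interval, using arclength. A real function $f\in L^1(\Gamma)$ *has at most $n$ sign intervals* if $\Gamma$ can be partitioned into at most $n$ intervals, on each of which $f\ge0$ a.e. or $f\le0$ a.e.

Let $u$ be continuous in the interior of the surface. We say that $f$ *records the sign of $u$* if almost every $x$ with $f(x)\ne0$ is the endpoint of a short interior segment on which $u$ has the sign of $f(x)$.

**Lemma 1.** *If $f$ records the sign of $u$, then $f$ has at most $C\nu(u)$ sign intervals. The constant depends only on the topology of the surface.*

*Proof.* Fix a boundary circle, and let $E$ be the set of its points where $f\neq0$ and such a segment exists. Suppose that $x_1,\dots,x_{2m}\in E$ are cyclically ordered and carry alternating signs. Each of their segments lies in one nodal domain. In each nodal domain that occurs, join the corresponding points $x_i$ by an embedded tree. This gives $t\le\nu(u)$ disjoint trees.

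Cap all boundary circles by discs to obtain a closed surface $\Sigma$, and contract each tree to a point. The $2m$ arcs of our circle become a graph in $\Sigma$ with $t$ vertices and $2m$ edges. There are no loops, since each edge joins trees of opposite signs.

The cap of our circle is a face and uses $2m$ of the $4m$ edge sides. Every other face uses at least two, so there are at most $m+1$ faces. Euler's inequality gives $t-2m+(m+1)\ge\chi(\Sigma)$. Hence $m\le\nu(u)+1-\chi(\Sigma)$.

Now cut the circle open. Let $b(x)$ be the length of the longest increasing sequence of points of $E$, all at most $x$, with alternating signs. This function is nondecreasing and bounded by $C\nu(u)$. If $x<y$ are points of $E$ of opposite signs, then $b(x)<b(y)$. So the level sets of $b$ are sign intervals. ∎

**Lemma 2.** *Let $f_1,\dots,f_N\in L^1(\Gamma)$ each have at most $n$ sign intervals. Suppose that a finite atomless measure $m$ satisfies $\sum_k(\int_If_k)^2\le m(I)$ for every interval $I$. Then*

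$$\sum_k\|f_k\|_1^2\le Cn\log^2(2nN)\,m(\Gamma).$$

*Proof.* Normalize $m(\Gamma)=1$ and put $J=\lceil\log_2(nN)\rceil$. Repeated bisection gives nested partitions $\mathcal D_j$, $0\le j\le J$, into $2^j$ intervals of measure $2^{-j}$.

Every interval is a disjoint union of at most two members of each $\mathcal D_j$ and at most two leftover intervals of measure at most $2^{-J}$. By hypothesis, the integral of $f_k$ over a leftover interval is at most $2^{-J/2}$ in absolute value. Decomposing the sign intervals of $f_k$ in this way and using Cauchy–Schwarz, we get

$$\|f_k\|_1\le\sqrt{2n}\sum_{j=0}^J\Big(\sum_{Q\in\mathcal D_j}\Big(\int_Qf_k\Big)^2\Big)^{1/2}+2n\,2^{-J/2}.$$

Take the $\ell^2$ norm in $k$. For each $j$ we have $\sum_k\sum_{Q\in\mathcal D_j}(\int_Qf_k)^2\le1$. The result is therefore at most $(J+1)\sqrt{2n}+2\sqrt n$. ∎

The two lemmas give the following.

**Proposition 3.** *Suppose that $f_k$ records the sign of $u_k$ for each $k$. Let $N\ge2$, and let $m_N$ be a finite atomless measure with $\sum_{k\le N}(\int_If_k)^2\le m_N(I)$ for all intervals $I$. Then, for $1\le n\le N$,*

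$$\sum_{k\le N,\ \nu(u_k)\le n}\|f_k\|_1^2\le Cn\,m_N(\Gamma)\log^2N.$$

## 3. A dispersive inequality

**Lemma 4.** *Let $\kappa>0$, and let $w\in L^2(\mathbb R^2)$ be real, with compact support of diameter at most $d$. If $\sigma=(\Delta+\kappa^2)w$ is a finite measure with total variation $\|\sigma\|$, then*

$$\|w\|_2^2\le C\kappa^{-2}(1+\kappa d)^{1/2}\|\sigma\|^2,$$

*where $C$ is absolute.*

*Proof.* Let $Y_0,Y_1$ be the Bessel functions of the second kind. The function $\frac14Y_0(\kappa|x|)$ is a fundamental solution of $\Delta+\kappa^2$. Differentiating with respect to $\kappa^2$ shows that

$$\Psi(x)=\frac{|x|}{8\kappa}Y_1(\kappa|x|)\qquad\text{satisfies}\qquad(\Delta+\kappa^2)^2\Psi=\delta_0.$$

The function $\Psi$ is continuous, and $|\Psi(x)|\le C\kappa^{-2}(1+\kappa|x|)^{1/2}$.

Write $\check w(x)=w(-x)$. Since $w*\check w$ has compact support,

$$w*\check w=\Psi*(\Delta+\kappa^2)^2(w*\check w)=\Psi*\sigma*\check\sigma.$$

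Both sides are continuous. Evaluating at the origin gives

$$\|w\|_2^2=\iint\Psi(x-y)\,d\sigma(x)\,d\sigma(y),$$

and the bound follows. ∎

## 4. Proof of Theorem A

Inequality (1) is trivial for $n>N$, so we assume $n\le N$. It implies the density statement. Indeed, the number of $k\in(N/2,N]$ violating (2) is then at most $CN/\min_{k>N/2}\omega_k=o(N)$. The same deduction works with the modified exponents.

### 4.1. Neumann conditions

The eigenfunctions are continuous on $\overline\Omega$, by flattening the boundary, reflecting and applying De Giorgi–Nash regularity. Hence $f_k=u_k|_{\partial\Omega}$ records the sign of $u_k$.

Let $\Omega_\delta$ be the set of points of $\Omega$ within distance $\delta$ of the boundary. Integrating the derivative of $v^2$ along vertical lines in Lipschitz graph charts gives the standard trace inequality

$$\int_{\partial\Omega}v^2+\frac1\delta\int_{\Omega_\delta}v^2\le C\|v\|_2\|v\|_{H^1}. \tag{4}$$

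For $v=\sum_{k\le N}c_ku_k$, the right side is at most $CN^{1/2}\sum c_k^2$. By duality,

$$\sum_{k\le N}\Big(\int_If_k\Big)^2\le CN^{1/2}|I|. \tag{5}$$

We claim that for every $k$,

$$\|f_k\|_1^2\ge ck^{-1/4}. \tag{6}$$

This is clear for $k=1$. For $k\ge2$, let $\kappa=\sqrt{\lambda_k}$ and let $w$ be the extension of $u_k$ by zero. Green's formula gives

$$\langle(\Delta+\kappa^2)w,\psi\rangle=\int_{\partial\Omega}f_k\,\partial_n\psi,\qquad\psi\in C_c^\infty(\mathbb R^2).$$

Let $w_\delta$ be a standard mollification of $w$ at scale $\delta=\eta/\kappa$, where $0<\eta<1$. Then

$$\|(\Delta+\kappa^2)w_\delta\|_1\le C\delta^{-1}\|f_k\|_1.$$

For $|y|\le\delta$, either the segment $[x,x+y]$ lies in $\Omega$, or those of its endpoints that lie in $\Omega$ belong to $\Omega_\delta$. By (4),

$$\|w(\cdot+y)-w\|_2^2\le\delta^2\|\nabla u_k\|_2^2+4\int_{\Omega_\delta}u_k^2\le C\eta.$$

Fix $\eta$, independently of $k$, so small that $\|w_\delta\|_2\ge\frac12$. Lemma 4 applied to $w_\delta$ gives $1\le C\kappa^{1/2}\|f_k\|_1^2$, which is (6).

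Proposition 3, (5) and (6) now give

$$cN^{-1/4}\,\#\{k\le N:\nu(u_k)\le n\}\le CnN^{1/2}\log^2N.$$

This is (1).

### 4.2. Dirichlet conditions

Let $\Omega$ be bounded and finitely connected, and assume (3). Filling in isolated boundary points changes neither the eigenfunctions nor their nodal counts, so assume there are none. By Koebe's theorem there is a conformal map $\varphi:U\to\Omega$, where $U$ is a bounded domain whose boundary $\Gamma$ consists of finitely many disjoint circles.

Let $G$ and $P$ be the Green function and Poisson kernel of $U$. Put

$$v_k=u_k\circ\varphi,\qquad F_k=\lambda_k|\varphi'|^2v_k\in L^1(U).$$

Conformal invariance of the Green function gives $v_k(y)=\int_UG(y,z)F_k(z)\,dz$. Define $f_k\in L^1(\Gamma)$ by

$$f_k(\zeta)=\int_UP(z,\zeta)F_k(z)\,dz.$$

For $g\in L^\infty(\Gamma)$, let $H_g$ be its Poisson integral composed with $\varphi^{-1}$. Fubini's theorem gives

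$$\int_\Gamma gf_k=\lambda_k\int_\Omega H_gu_k. \tag{7}$$

**Step 1: $f_k$ records the sign of $v_k$.** Fix one boundary circle, with normal $\mathbf n$ pointing into $U$, and fix a small $t_0>0$. For $z\in U$, let $z^*$ be a nearest point of that circle and put $\delta=|z-z^*|$. For $\zeta$ on the circle and $0<t<t_0$, put $y=\zeta+t\mathbf n$ and $r=|\zeta-z^*|$.

Comparison with the explicit Green function of a disc, or of its exterior, gives

$$G(y,z)\le C\log\Big(1+\frac{t\delta}{|y-z|^2}\Big).$$

We always have $|y-z|\ge cr$. If $t\le\delta/2$, then also $|y-z|\ge\delta/2$, so $G(y,z)/t\le C\delta/(r^2+\delta^2)$. For $t>\delta/2$, use that $t^{-1}\log(1+At)$ is decreasing in $t$ when $A>0$. In both cases,

$$\frac{G(\zeta+t\mathbf n,z)}t\le\frac C\delta\log\Big(1+\frac{\delta^2}{r^2}\Big).$$

The integral of the right side in $\zeta$ is bounded uniformly in $z$. By Tonelli's theorem, for almost every $\zeta$ this majorant is integrable against $|F_k(z)|\,dz$. Dominated convergence then gives $v_k(\zeta+t\mathbf n)/t\to f_k(\zeta)$ as $t\to0$, for almost every $\zeta$. This proves Step 1. Note that $\nu(v_k)=\nu(u_k)$.

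**Step 2: the $L^1$ bound.** Let $w$ be the extension of $u_k$ by zero, and let $\psi\in C_c^\infty(\mathbb R^2)$. Let $H$ be the harmonic function on $\Omega$ with $\psi-H\in H_0^1(\Omega)$. Then $|H|\le\|\psi\|_\infty$, so $H=H_g$ for some $g$ with $\|g\|_\infty\le\|\psi\|_\infty$.

We have $\int\nabla u_k\cdot\nabla H=0$. Testing the eigenvalue equation with $\psi-H$ and using (7), we obtain

$$\langle(\Delta+\lambda_k)w,\psi\rangle=\lambda_k\int_\Omega u_kH=\int_\Gamma gf_k.$$

So $(\Delta+\lambda_k)w$ is a measure of total variation at most $\|f_k\|_1$. Lemma 4 yields

$$\|f_k\|_1^2\ge c\lambda_k^{3/4}. \tag{8}$$

**Step 3: periods.** Let $A\ge0$ be the Dirichlet Laplacian of $\Omega$ and let $\Lambda=\lambda_N$. For a Borel set $I\subset\Gamma$, write $H_I=H_{\mathbf 1_I}$ and set

$$q_I=H_I-\Lambda(A+\Lambda)^{-1}H_I.$$

The maximum principle, applied on a smooth exhaustion of $\Omega$, gives $0\le q_I\le H_I\le1$. By (7),

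$$\langle q_I,u_k\rangle=\frac1{\lambda_k+\Lambda}\int_If_k.$$

Bessel's inequality therefore gives

$$\sum_{k\le N}\Big(\int_If_k\Big)^2\le4\Lambda^2\int_\Omega q_I^2\le4\Lambda^2\int_\Omega q_I=:m_N(I).$$

The set function $m_N$ is nonnegative and additive. It is dominated by the absolutely continuous measure $I\mapsto4\Lambda^2\int_\Omega H_I$, so it is a finite atomless measure.

The function $q=q_\Gamma$ satisfies $\Delta q=\Lambda q$ and $0\le q\le1$. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$, and let $I_0$ be the modified Bessel function. The mean value formula for this equation gives

$$q(x)\le \frac1{I_0(\sqrt\Lambda\,d(x))}\le Ce^{-\sqrt\Lambda\,d(x)/2}.$$

By (3), $m_N(\Gamma)\le CN^{2-a/2}$.

Proposition 3 and (8) now show that

$$\#\{N/2<k\le N:\nu(u_k)\le n\}\le CnN^{5/4-a/2}\log^2N.$$

Summing over dyadic blocks completes the proof of Theorem A. ∎

## 5. Surfaces: the density statement in Theorem B

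We use standard semiclassical calculus [Zw] and identify vectors with covectors. For $k\ge2$ put $h=h_k=\lambda_k^{-1/2}$. Let $f_k=u_k|_{\partial M}$ in the Neumann case, and $f_k=\lambda_k^{-1/2}\partial_nu_k$ in the Dirichlet case, now with the inward normal. Then $f_k$ records the sign of $u_k$.

Estimate (5) holds in both cases. For Neumann conditions the proof is unchanged. For Dirichlet conditions, apply (4) to the first derivatives of $v=\sum_{k\le N}c_k\lambda_k^{-1/2}u_k$. Elliptic regularity gives $\|v\|_{H^1}\|v\|_{H^2}\le CN^{1/2}\sum c_k^2$, and duality gives (5).

Extend the metric smoothly to a closed surface $X\supset M$, and let $w_k$ be the extension of $u_k$ by zero. The next lemma replaces Lemma 4.

**Lemma 5.** *Each $z_0\in\mathcal R$ has a neighbourhood $W\subset T^*M^\circ$ such that, for $a\in C_c^\infty(W)$ and $A=\operatorname{Op}_h(a)$,*

$$\|Aw_k\|_2^2\le C_ah^{-1/2}\|f_k\|_1^2+O(h^\infty).$$

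*Proof.* Drop the index $k$. Let $P=-h^2\Delta_X-1$ and $U(t)=e^{-itP/(2h)}$. This group quantizes the geodesic flow $G^t$, with speed $|\xi|$. Green's formula gives $Pw=\pm h\gamma^*f$. Here $\gamma\psi=\psi|_{\partial M}$ in the Dirichlet case, and $\gamma\psi=h\partial_n\psi|_{\partial M}$ in the Neumann case.

Let the chord through $z_0$ occupy the time interval $[-\tau_-,\tau_+]$. By transversality we can choose $T_\pm>\tau_\pm$ so that the geodesic lies outside $M$ during $[-T_-,-\tau_-)$ and $(\tau_+,T_+]$. Since $w$ vanishes outside $M$, Egorov's theorem shows, for small $W$, that $AU(T_-)w$ and $AU(-T_+)w$ are $O(h^\infty)$ in $L^2$.

Duhamel's formula thus gives two expressions for $Aw$:

$$Aw=\frac i{2h}\int_0^{T_-}AU(s)Pw\,ds+O(h^\infty)=-\frac i{2h}\int_0^{T_+}AU(-t)Pw\,dt+O(h^\infty).$$

Taking the inner product of one with the other,

$$\|Aw\|_2^2\le\tfrac14|\langle\gamma \mathcal K\gamma^*f,f\rangle|+O(h^\infty),\qquad \mathcal K=\int_0^{T_+}\!\!\int_0^{T_-}U(t)A^*AU(s)\,ds\,dt.$$

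It remains to show that the kernel of $\gamma\mathcal K\gamma^*$ is uniformly $O(h^{-1/2})$.

The kernel of the integrand is $O(h^\infty)$, with all derivatives, away from the set of $(t,s,x,y)$ for which $x$ and $y$ are the base points of $G^tz$ and $G^{-s}z$ for some $z\in\operatorname{supp}a$. For $x,y\in\partial M$, this condition forces $(t,s)$ to be close to $(\tau_+,\tau_-)$, and $(x,y)$ to be close to the ends of the chord. So we may insert a smooth cutoff in $(t,s)$ supported near $(\tau_+,\tau_-)$.

Put $r=s+t$ and write the integrand as $U(r)B_s$, where $B_s=U(-s)A^*AU(s)$. By Egorov's theorem, $B_s$ is a pseudodifferential operator microlocalized near the initial covector of the chord.

The ends of the chord are not conjugate. Hence $(y,\eta)\mapsto(\exp_y(r\eta),y)$ is a diffeomorphism near that covector, for $r$ near $\tau_++\tau_-$. The kernel of the Fourier integral operator $U(r)B_s$ therefore has the WKB form

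$$h^{-1}e^{iS/h}\,b(r,s,x,y;h)+O(h^\infty),\qquad S=\frac{d(x,y)^2}{2r}+\frac r2.$$

Here $d(x,y)$ is the length of the nearby geodesic from $y$ to $x$, and $b$ is bounded with all its derivatives. Applying $h\partial_n$ in $x$ or $y$ preserves this form.

Since $\partial_r^2S=d^2/r^3\ge c$, van der Corput's lemma shows that integration in $r$ gains a factor $h^{1/2}$. This gives the required bound. ∎

Fix $\varepsilon>0$ and a compact subset of $\mathcal R$ of measure at least $\rho(M)-\varepsilon$. Choose a smooth symbol $a$ with $0\le a\le1$ that equals $1$ on this set and is compactly supported in a finite union of neighbourhoods $W$. By a partition of unity, the estimate of Lemma 5 holds for this $a$.

We use the interior local Weyl law (see [ZZ]; by finite propagation speed it is the same for both boundary conditions). With $\mu$ the normalized Liouville measure, it states that

$$\frac1N\sum_{2\le k\le N}\|\operatorname{Op}_{h_k}(a)w_k\|_2^2\longrightarrow\int_{S^*M}a^2\,d\mu\ \ge\ \rho(M)-\varepsilon.$$

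Each summand is at most $1+o(1)$. So the set $\mathcal G$ of $k$ for which the summand is at least $\varepsilon$ has lower density at least $\rho(M)-2\varepsilon$.

For large $k\in\mathcal G$, Lemma 5 gives $\|f_k\|_1^2\ge c_\varepsilon k^{-1/4}$. By Proposition 3 and (5), inequality (1) holds when $k$ is restricted to $\mathcal G$, with a constant independent of $n$ and $N$. Thus the indices $k\in\mathcal G$ violating (2) have density zero. Letting $\varepsilon\to0$ proves the first assertion of Theorem B.

## 6. Only the hemisphere has no regular chord

Since $\mathcal R$ is open, the following proposition completes the proof of Theorem B. Its last step adapts Green's argument for wiedersehen surfaces [Gr]; compare Bangert [Ba].

**Proposition 6.** *If $M$ has no regular chord, then $M$ is a round hemisphere.*

*Proof.* Let $s$ be arclength on $\partial M$, with unit tangent $\mathbf t$ and inward normal $\mathbf n$. Let $\beta\in C^\infty(X)$ be positive on $M^\circ$, negative outside $M$, and equal to the signed distance near $\partial M$. Put

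$$E(s,\theta,t)=\exp_s\big(t(\cos\theta\,\mathbf t+\sin\theta\,\mathbf n)\big),\qquad F=\beta\circ E.$$

For $0<\theta<\pi$, let $\ell(s,\theta)\in(0,\infty]$ be the first return time to $\partial M$. It is lower semicontinuous. It is finite almost everywhere, because the flow preserves Liouville measure and $SM$ has finite volume.

Let $O$ be the open set of $(s,\theta)$ for which the first return exists and is transversal. On $O$, the hypothesis says that $\partial_\theta E=0$ at $t=\ell$. So the length and the endpoint of the chord are smooth on $O$ and have zero $\theta$-derivative.

The map $E$ is a submersion for $0<\theta<\pi$, since its lift to $SX$ is a local diffeomorphism. By parametric transversality, for almost every $s$, zero is a regular value of $F(s,\cdot,\cdot)$ on $(0,\pi)\times(0,\infty)$. Call $s$ *good* if this holds and $\ell(s,\theta)$ is finite for some $\theta$. Almost every $s$ is good.

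**Step 1: for good $s$, we have $\{s\}\times(0,\pi)\subset O$.** Suppress $s$ from the notation. Suppose that a first return $t_1=\ell(\theta_1)$ is tangential. Then $\partial_tF=0$ at $(\theta_1,t_1)$, so $\partial_\theta F\ne0$ there, and the zero set of $F$ is locally a graph $\theta=g(t)$.

For $\theta$ on one side of $\theta_1$ and close to it, $F(\theta,t_1)<0$. For these $\theta$ we have $\ell(\theta)<t_1$, and lower semicontinuity gives $\ell(\theta)\to t_1$ as $\theta\to\theta_1$. Choose such a $\theta$ that is a regular value of $g$. Then both $\partial_\theta F$ and $\partial_tF=-g'\partial_\theta F$ are nonzero at $(\theta,\ell(\theta))$. This is a regular chord, a contradiction.

So every first return is transversal, and $\ell$ is locally constant where it is finite. By lower semicontinuity, a component of $\{\theta:\ell(\theta)<\infty\}$ is also closed in $(0,\pi)$. This proves Step 1.

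**Step 2: the boundary is geodesic.** Fix a good $s_0$. For $s$ near $s_0$, let $L(s)$ and $\Phi(s)$ be the length and endpoint of the chord with $\theta=\pi/2$. These functions are smooth. If $s$ is good, all chords from $s$ have this length and endpoint, and the first variation formula gives

$$L'(s)=\Phi'(s)\cos\theta^*-\cos\theta,\qquad0<\theta<\pi,$$

where $\theta^*$ is the angle with $\mathbf t$ on arrival.

In particular $\Phi'(s_0)\ne0$. So for almost every $s$ near $s_0$, both $s$ and $\Phi(s)$ are good. For such $s$, reversing the chords from $\Phi(s)$ shows that $\theta^*$ takes every value in $(0,\pi)$. Hence $L'(s)=0$ and $\Phi'(s)=\pm1$. By continuity, $L$ is constant near $s_0$, and

$$G^L\big(s,\ \cos\theta\,\mathbf t+\sin\theta\,\mathbf n\big)=\big(\Phi(s),\ \Phi'\cos\theta\,\mathbf t-\sin\theta\,\mathbf n\big) \tag{9}$$

for all $s$ near $s_0$ and all $\theta\in[0,\pi]$.

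Define the geodesic curvature by $\nabla_{\mathbf t}\mathbf t=k_g\mathbf n$. At unit vectors tangent to $\partial M$, let $\mathcal X$ be the generator of the geodesic flow and $\mathcal V$ the vertical vector in the direction $\mathbf n$. Differentiating (9) in $\theta$ and in $s$, at $\theta=0$, gives

$$dG^L\mathcal V=-\mathcal V,\qquad dG^L\big(\mathcal X+k_g(s)\mathcal V\big)=\mathcal X+k_g(\Phi(s))\mathcal V.$$

Since $dG^L\mathcal X=\mathcal X$, we get $k_g(\Phi(s_0))=-k_g(s_0)$.

At every good $s$ we have $F(s,0,t)\ge0$ for $0\le t\le L(s)$, which forces $k_g(s)\le0$. Good points are dense, so $k_g\le0$ everywhere. The preceding identity then gives $k_g\equiv0$.

**Step 3: $M$ is a disc.** Now every chord is transversal, so $O=\{\ell<\infty\}$. By Step 2 and density, $d\ell=0$ on $O$. Fix a boundary circle $\Gamma$. As in Step 1, lower semicontinuity shows that $\ell$ equals a constant $L$ on $\Gamma\times(0,\pi)$. Then (9) holds on all of $\Gamma\times[0,\pi]$, with $\Phi(s)=s+L$.

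Fix $s$, and let $J_\theta(t)$ be the scalar normal Jacobi field $\partial_\theta E$. It satisfies $J_\theta(0)=J_\theta(L)=0$ and $J_\theta'(0)=1$. Since $F=\theta J_0(t)+O(\theta^2)$, we have $J_0\ge0$ on $[0,L]$. Zeros of $J_\theta$ are simple, so $J_0>0$ on $(0,L)$ and the number of zeros in $(0,L)$ does not depend on $\theta$. Thus $J_\theta>0$ on $(0,L)$ for all $\theta$.

Collapse each of the sides $t=0$ and $t=L$ of $[0,\pi]\times[0,L]$ to a point. Then $E(s,\cdot,\cdot)$ induces a local homeomorphism from the resulting closed disc to $M$. At the two collapsed points this follows from polar coordinates and (9). The map is therefore a covering, and Euler characteristics show that its degree is one. So $M$ is a disc and $\partial M$ has length $2L$.

**Step 4: the metric is round.** Along a chord, let $Y$ be the normal component of $\partial_sE$. By (9), $Y'(0)=Y'(L)=0$, $Y(0)\neq0$ and $|J'(L)|=1$. Positivity of $J$ gives $J'(L)=-1$, and the Wronskian gives $Y(L)=-Y(0)$.

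Extend the Gauss curvature $K(t)$ along the chord $L$-periodically. Every solution of $y''+Ky=0$ then satisfies $y(t+L)=-y(t)$. By Sturm separation, consecutive zeros of any nonzero solution are exactly $L$ apart. So the lowest Dirichlet eigenvalue of $-\partial_t^2-K$ on each interval $[t_0,t_0+L]$ is zero.

Test with $\sin(\pi(t-t_0)/L)$ for $t_0=0$ and $t_0=L/2$, and add the results. This gives

$$\int_0^LK\,dt\le\frac{\pi^2}L,$$

with equality only if $J(t)=\frac L\pi\sin\frac{\pi t}L$.

The vectors tangent to chords form an open and closed subset of $SM^\circ$, so they fill it. The Gauss–Bonnet and Santaló formulas give

$$4\pi^2=\int_{SM}K=\int_{\partial M}\int_0^\pi\Big(\int_0^LK\,dt\Big)\sin\theta\,d\theta\,ds\le2L\cdot2\cdot\frac{\pi^2}L=4\pi^2.$$

So equality holds on every chord. The metric is $dt^2+(\frac L\pi\sin\frac{\pi t}L)^2d\theta^2$ with $0\le\theta\le\pi$ and $0\le t\le L$, which is a round hemisphere. ∎

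## 7. The Neumann square: proof of Theorem C

Let $\lambda>0$. Let $\mathcal P$ be the set of integers $p\ge0$ for which $\bar p=\sqrt{\lambda-p^2}$ is an integer. Put $r=|\mathcal P|$ and $n=\max\mathcal P$, so that $\sqrt{\lambda/2}\le n\le\sqrt\lambda$. We prove that

$$\nu(u)\ge cn/r^3. \tag{10}$$

This suffices, since $r=O_\varepsilon(\lambda^\varepsilon)$ by the divisor bound.

Write $u=\sum_{p\in\mathcal P}a_p\cos px\cos\bar py$ with $\sum a_p^2=1$. Put $f(x)=u(x,0)$ and $g(y)=u(0,y)$. By Lemma 1, each of these functions has at most $K=C\nu(u)$ sign changes on $\mathbb R/2\pi\mathbb Z$. We may assume that $K\le c_0n/r^3$ for a small absolute constant $c_0$, since otherwise (10) holds.

**Step 1: the two axis terms dominate.** We localize the classical quadrature proof of the Bernstein–Szegő inequality. Let $F(x)=\sum_{|j|<n}(1-|j|/n)e^{ijx}\ge0$ be the Fejér kernel, and set

$$L_f(t)=\sum_p\Big(1-\frac pn\Big)a_p\cos pt,\qquad T_f(t)=\sum_p\frac pn\,a_pe^{ipt}.$$

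Let $x_j=\alpha+2\pi j/n$. Averaging $f(x)F(t-x)$ over these $n$ points retains only the frequencies $0$ and $\pm n$, so

$$\frac1n\sum_{j=0}^{n-1}f(x_j)F(t-x_j)=L_f(t)+\operatorname{Re}\big(e^{in(\alpha-t)}T_f(t)\big). \tag{11}$$

Let $\delta(t)$ be the distance from $t$ to the nearest sign change of $f$. The weights $F(t-x_j)/n$ sum to one. Those at distance at least $\delta(t)$ from $t$ sum to at most $C\min(1,1/(n\delta(t)))$. All other terms on the left of (11) have one sign, independent of $\alpha$. Also $\|f\|_\infty\le\sqrt r$.

Choose $\alpha$ so that the last term of (11) has the opposite sign and modulus $|T_f(t)|$. We obtain

$$|T_f(t)|\le|L_f(t)|+C\sqrt r\,\min\Big(1,\frac1{n\delta(t)}\Big).$$

The error term has norm at most $C\sqrt{rK/n}$ in $L^2(dt/2\pi)$. The same argument applies to $g$, with $\bar p$ as the frequency of $a_p$. Since $\|L_f\|,\|L_g\|\le1$,

$$1\le\frac\lambda{n^2}=\|T_f\|^2+\|T_g\|^2\le\|L_f\|^2+\|L_g\|^2+C\sqrt{rK/n}.$$

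In $\|L_f\|^2+\|L_g\|^2$, the coefficient of $a_p^2$ is $1$ if $p\bar p=0$. Otherwise it is

$$\tfrac12\big[(1-p/n)^2+(1-\bar p/n)^2\big]\le\tfrac12,$$

because $p+\bar p\ge n$. Therefore

$$\sum_{p\bar p\ne0}a_p^2\le C\sqrt{rK/n}\le C\sqrt{c_0}/r.$$

For small $c_0$ it follows that $\lambda=n^2$ and

$$f=a_0+a_n\cos nx+v,\qquad\|v\|_\infty\le\tfrac14,\qquad a_0^2+a_n^2\ge\tfrac12,$$

where $v$ has only frequencies $0<|p|<n$. After exchanging $x$ and $y$ and changing the sign of $u$ if necessary, we have $|a_n|\ge a_0\ge0$. In particular $|a_n|\ge\frac12$.

**Step 2: sampling.** The sets $Z_\pm=\{x:a_n\cos nx=\pm|a_n|\}$ are two interlaced cosets of $\frac{2\pi}n\mathbb Z$. On $Z_+$ we have $f>0$. On $Z_-$ we have $f\le v$ and $f'=v'$, and $v$ has mean zero there.

Restricted to $Z_-$, each of $v$ and $v'$ is a combination of at most $2r$ characters of $\mathbb Z/n\mathbb Z$. Any such function $\psi$ satisfies $\max|\psi|\le2r\operatorname{mean}|\psi|$. Consider three cases.

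* Suppose $v$ does not vanish identically on $Z_-$. Its negative part has mean $\frac12\operatorname{mean}|v|$ there, so $f<0$ at no fewer than $n/(4r)$ points of $Z_-$.
* Suppose $v$ vanishes on $Z_-$ but $v\not\equiv0$. Since $v$ has degree less than $n$, it cannot have $n$ double zeros. So $v'$ does not vanish identically on $Z_-$, and hence it is nonzero at no fewer than $n/(2r)$ points of $Z_-$. Near each of them $f$ takes negative values.
* Suppose $v\equiv0$ and $|a_n|>a_0$. Then $f<0$ on all of $Z_-$.

In each case $f$ takes negative values in at least $n/(4r)$ of the gaps of $Z_+$. Thus $K\ge n/(2r)$, contrary to our assumption.

The only remaining possibility is $u=a_0(\cos ny\pm\cos nx)$. Each nodal domain of this function has area at most $2\pi^2/n^2$, so $\nu(u)\ge n^2/2$. This proves (10). ∎
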